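\documentclass[a4paper, reqno, 12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bfi}{\mathbf{i}}
\newcommand{\bfj}{\mathbf{j}}
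\newcommand{\bfs}{\mathbf{s}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\uf}{\mathrm{uf}}
\newcommand{\wts}{\widetilde{\bfs}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\codeg}{codeg}

\begin{document}

\title{Cluster monomials and dual canonical bases on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analog for quasi-split symmetric spaces of the Fomin--Zelevinsky conjecture on dual canonical bases. Let $G/K$ be quasi-split, with $G$ simply connected and with no factor $SL_{2n+1}/S(GL_n\times GL_{n+1})$. We show that its quantized coordinate ring has an upper global basis for its natural anti-involution, and that this basis contains all quantum cluster monomials. The basis is compatible with the closures of all double Bruhat cells of $G/K$, and it induces on each cell a basis containing the cluster monomials of that cell. It differs from the basis of Bao and Song, which misses cluster monomials already for $SL_2/SO_2$.
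\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Cluster algebras}

Fomin and Zelevinsky \cite{FZ02} introduced cluster algebras with the expectation that, in coordinate rings from Lie theory, every cluster monomial lies in the dual canonical basis. For quantum unipotent cells this was proved by Kang--Kashiwara--Kim--Oh \cite{KKKO18} in symmetric type and by Qin \cite{Qin20b} in general. Qin's proof identifies the dual canonical basis with the common triangular basis of \cite{Qin17}.

Recently Fei and Liu \cite{FL26} constructed the common triangular basis for every skew-symmetrizable quantum seed with a reddening sequence. They gave criteria for it to be an upper global basis, and they settled the case of the quantized coordinate ring of a simply connected semisimple group.

\subsection{Symmetric spaces}

Let $G$ be a simply connected semisimple group over $\BC$, and let $K$ be the fixed-point subgroup of an involution $\theta$. Several structures on $G$ have been extended to the symmetric space $S=G/K$. It is stratified by double Bruhat cells $\mathring S_w$ \cite{Lu14,BS26}, and it has a totally nonnegative part \cite{Bao26}. Its quantized coordinate ring \cite{Nou96,Let03} has an integral form and a canonical basis, constructed by Bao and Song \cite{BS24}.

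Ye \cite{Ye26} found cluster structures on $SL_n/SO_n$ and its strata by folding the seeds of double Bruhat cells. The same paper proposes seeds for all quasi-split pairs other than $(SL_{2n+1},S(GL_n\times GL_{n+1}))$, and conjectures that all strata of all symmetric spaces have upper cluster structures.

This raises the question of Fomin and Zelevinsky for $S$. For the basis of \cite{BS24} the answer is negative: when $S=SL_2/SO_2$, that basis does not contain the square of the frozen variable (Remark~\ref{rem:BS}). One therefore has to find the right basis as well.

\subsection{Main results}

Throughout, $\theta$ is quasi-split and $(G,K)$ has no factor $(SL_{2n+1},S(GL_n\times GL_{n+1}))$. This includes all split pairs, such as $SL_n/SO_n$, $Sp_{2n}/GL_n$ and the split pair of type $E_8$, and it includes the diagonal case.

Let $A=\bigoplus_\lambda V(\lambda)$ be the quantized coordinate ring of $S$, over $\BQ(v)$ with $v=q^{1/2}$. We use Chevalley generators for which the coproduct is symmetric. Then $A$ has a bar involution that commutes with these generators and reverses products. Let $\bB(\lambda)$ be Kashiwara's upper global basis of the summand $V(\lambda)$, and let $\CL$ be the crystal lattice spanned by all the $\bB(\lambda)$. Let $A_R$ be the integral form of $A$ over $R=\BZ[v^{\pm1}]$.

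\begin{thmintro}[Theorems~\ref{thm:main} \& \ref{thm:strata}]
For each $\beta\in\bB(\lambda)$ there is a unique bar-invariant element of $A_R$ congruent to $\beta$ modulo $v\CL$. These elements form a basis $\bB$ of $A_R$ with the following properties.
\begin{itemize}
\item $A_R$ is a partially compactified quantum upper cluster algebra, and $\bB$ consists of the regular elements of its common triangular basis. In particular, $\bB$ contains all quantum cluster monomials.
\item At $v=1$, the ideal of the closure of each stratum $\mathring S_w$ is spanned by a subset of $\bB$.
\item The remaining elements of $\bB$, multiplied by Laurent monomials in the frozen variables of $\mathring S_w$, give a basis of $\BC[\mathring S_w]$ containing all its cluster monomials.
\end{itemize}
\end{thmintro}

We call $\bB$ the \emph{dual canonical basis} of $S$. Its definition makes no reference to cluster algebras. In the diagonal case it is Kashiwara's basis up to powers of $v$, by \cite{FL26}. To our knowledge, outside that case no canonical basis of a quantum symmetric space was known to contain the cluster monomials. The proof also shows that $\BC[\mathring S_w]$ is the upper cluster algebra of the seed proposed in \cite{Ye26}, for all the pairs above.

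The induction on conjugacy classes in \cite{Ye26} is special to $SL_n/SO_n$, and we use the action of the quantum group instead. Two facts about the folded seeds drive the argument. First, they have maximal green sequences, obtained by a symmetric version of the sequence in \cite{SW21}. Second, each Chevalley generator acts on the monomials of a suitable seed by $X^m\mapsto[m_f]X^{m+\xi}$. For the lowering generators this seed is reached only by mutating a highest weight vector, and this is where the symmetric pair enters.

Realizing Chevalley generators through boundary potentials is an idea from \cite{GS19}, and \cite{FL26} develops it for general seeds. Lemmas~\ref{lem:perfect} and~\ref{lem:crystal} are versions of general results in \cite{FL26}; we include short direct proofs for our setting. We do not treat the excluded pairs or pairs that are not quasi-split, and we make no claim about positivity of $\bB$.

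\section{Preliminaries}

\subsection{Cluster algebras}

Let $R=\BZ[v^{\pm1}]$ and $q=v^2$. A \emph{quantum seed} $\bfs$ \cite{BZ05} has a finite set $J$ of vertices, a subset $J_\uf$ of mutable vertices, and an exchange matrix with columns $p_k\in\BZ^J$ for $k\in J_\uf$. It also has a skew-symmetric integral form $\Lambda$ on $\BZ^J$ with
\begin{equation}\label{eq:compatible}
\Lambda(e_l,p_k)=-\delta_{kl}r_k,\qquad r_k>0 .
\end{equation}
Its cluster variables $X_l=X^{e_l}$ generate a quantum torus $\LP(\bfs)$ with $R$-basis $X^m$ ($m\in\BZ^J$) and product $X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'}$. The bar involution inverts $v$, fixes each $X^m$ and reverses products. Mutation at $k$ replaces $X_k$ by $X^{-e_k+[p_k]_+}+X^{-e_k+[-p_k]_+}$.

The upper cluster algebra $\CU$ is the intersection of the tori of all seeds mutation equivalent to $\bfs$. Its partial compactification $\overline\CU$ consists of the elements with no negative powers of frozen variables. This condition can be tested in any one seed \cite[Lemma~2.12]{Qin25}.

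We write $\doteq$ for an equality that holds after each term is multiplied by a suitable power of $v$. A bar-invariant element which is $\doteq$ to a sum of distinct monomials $X^m$ is equal to that sum.

Put $C=\sum_k\BN p_k$. An element of $\LP(\bfs)$ has \emph{degree} $g$ if its exponents lie in $g+C$ and $X^g$ has coefficient $1$. It has \emph{codegree} $g$ if the same holds with $g-C$.

\begin{thm}\label{thm:triangular}
Suppose the mutable part of the exchange matrix has a reddening sequence. Then $\CU$ has a unique common triangular basis $\bL$. It is an $R$-basis of bar-invariant elements, and it has the following properties in every seed.
\begin{enumerate}
\item $\bL$ contains $X^m$ whenever the mutable coordinates of $m$ are nonnegative. Up to powers of $v$, it is stable under multiplication by frozen variables and their inverses.
\item Every $L\in\bL$ has a degree and a codegree, and $\deg$ and $\codeg$ are bijections $\bL\to\BZ^J$.
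\item Let $L\in\bL$, and let $\xi\in\BZ^J$ have nonnegative mutable coordinates. Define $L^\pm\in\bL$ by $\deg L^+=\xi+\deg L$ and $\codeg L^-=\xi+\codeg L$. Then
\begin{align*}
v^{-\Lambda(\xi,\deg L)}X^\xi L&\in L^++\textstyle\sum_{L'\neq L^+}v^{-1}\BZ[v^{-1}]L',\\
v^{-\Lambda(\xi,\codeg L)}X^\xi L&\in L^-+\textstyle\sum_{L'\neq L^-}v\BZ[v]L'.
\end{align*}
\item Let $k$ be mutable. In each $L\in\bL$, keep only the terms with exponents in $\deg L+\sum_{l\neq k}\BN p_l$. The result is the common triangular basis of the seed in which $k$ is frozen.
\item At $v=1$, $\bL$ becomes a basis of the classical upper cluster algebra.
\end{enumerate}
\end{thm}

The notion and its uniqueness are due to Qin \cite{Qin17}. Existence, with (1) and the statements about degrees, is proved in \cite[Section~1]{FL26}. The statements about codegrees are in \cite{Qin24,Qin20a}, part (4) is in \cite{Qin25}, and part (5) is in \cite{Qin24}.

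\begin{lem}\label{lem:support}
Let $\Sigma\subset\BZ^J$ satisfy $\Sigma+C\subset\Sigma$ or $\Sigma-C\subset\Sigma$. Then the elements of $\CU$ with all exponents in $\Sigma$ are spanned by a subset of $\bL$.
\end{lem}

\begin{proof}
In the first case, $L$ has all its exponents in $\Sigma$ if and only if $\deg L\in\Sigma$. Suppose that the expansion of $z$ in $\bL$ involves elements with degree outside $\Sigma$. Choose one of them, $L$, whose degree does not lie in $\deg L'+C$ for any other such $L'$. Then $X^{\deg L}$ occurs in $z$. In the second case, use codegrees.
\end{proof}

\subsection{Double Bruhat cells}\label{sec:dbc}

Let $(a_{ij})_{i,j\in I}$ be the Cartan matrix of $G$, with $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. Let $P$ and $Q$ be the weight and root lattices, and let $\omega_i$ be the fundamental weights. Put $(\alpha_i,\alpha_i)=2d_i$, $q_i=q^{d_i}$ and $[n]_i=(q_i^n-q_i^{-n})/(q_i-q_i^{-1})$.

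Let $\bU$ be the quantum group over $\BQ(v)$ with generators $E_i,F_i$ and $K_\mu$ ($\mu\in\frac12Q$), with the usual relations. We use the symmetric coproduct
\[
Y\mapsto Y\otimes K_{\alpha_i/2}+K_{-\alpha_i/2}\otimes Y\qquad(Y=E_i,F_i).
\]
Let $\CO_q(G)$ be the algebra of matrix coefficients of finite-dimensional modules of type one. $\bU$ acts on it by $(yz)(y')=z(y'y)$, and $\wt$ denotes the weight for this action. For weight vectors $z,z'$ and $Y=E_i,F_i$,
\begin{equation}\label{eq:leibniz}
Y(zz')=v^{(\alpha_i,\wt z')}Y(z)z'+v^{-(\alpha_i,\wt z)}zY(z').
\end{equation}
The bar involution of $\bU$ fixes $E_i,F_i$ and inverts $v$ and $K_\mu$. It reverses the coproduct. Hence $\bar z(y)=\overline{z(\bar y)}$ is an anti-involution of $\CO_q(G)$ commuting with $E_i$ and $F_i$.

For $\gamma\in W\omega_i$, let $\eta_\gamma\in V(\omega_i)$ be the extremal vector obtained from the highest weight vector by divided powers of the $F_j$. The quantum minor $\Delta_{\delta,\gamma}$ sends $y$ to the coefficient of $\eta_\delta$ in $y\eta_\gamma$. It is bar-invariant.

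Let $\CO$ be the algebra of linear forms on $\bU^{\geq0}$ spanned by the forms
\[
K_\mu x\mapsto q^{(\mu,\lambda)}\phi(x)\qquad(x\in\bU^+),
\]
where $\lambda\in P$ and $\phi$ lies in the graded dual of $\bU^+$. We call $\lambda$ the \emph{left weight}. For homogeneous $h$, put $|h|=\lambda-\wt h$. The algebra $\CO$ is a Noetherian domain. It is generated by the characters $\chi^\lambda$ and the forms $u_i$ of left weight $0$ dual to $E_i$. Define $t_\nu$ by $(t_\nu h)(K_\mu x)=q^{(\mu,\nu)}h(K_\mu x)$. It commutes with the bar involution and with the $E_i$, and
\begin{equation}\label{eq:shift}
t_\nu h=v^{(\nu,|h|)}\chi^\nu h=v^{-(\nu,|h|)}h\chi^\nu .
\end{equation}

We recall the seeds of \cite{BFZ05} in the form used in \cite{FG06,SW21}. A \emph{signed word} is a finite sequence of letters $\pm i$ ($i\in I$), placed along the real line. The letters $\pm i$ cut the line into intervals, which are the vertices of \emph{row} $i$. The bounded intervals are mutable.

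Consider a letter $\epsilon i$, with $\epsilon=\pm1$. Let $k$ and $l$ be the vertices of row $i$ on its left and right. For $j\neq i$, let $c_j$ be the vertex of row $j$ containing it, and put $c=\frac12\sum_{j\neq i}a_{ji}e_{c_j}$. The letter contributes
\begin{equation}\label{eq:columns}
\epsilon(e_l+c)\ \text{ to }p_k,\qquad-\epsilon(e_k+c)\ \text{ to }p_l,\qquad\tfrac\epsilon2a_{ij}(e_l-e_k)\ \text{ to }p_{c_j}.
\end{equation}
The columns are the sums of these contributions. The following moves act on signed words \cite{FG06,SW21}.
\begin{itemize}
\item[(M1)] Interchanging adjacent letters of opposite signs in different rows does not change the exchange matrix.
\item[(M2)] The \emph{flip} of adjacent letters $(-\epsilon i,\epsilon i)$ is the mutation at the vertex $k$ between them. If $k^\pm$ are the neighbors of $k$ in its row, then
\[
p_k=\epsilon\Bigl(e_{k^-}+e_{k^+}+\sum_{j\neq i}a_{ji}e_{c_j}\Bigr).
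\]
\item[(M3)] A braid move on a subword of constant sign is, up to relabeling, a sequence of mutations at vertices bounded by two letters of that subword.
\item[(M4)] Changing the sign of the first or last letter does not change the mutable part of the exchange matrix.
\end{itemize}

A signed word is \emph{double reduced} if its positive letters and its negative letters both form reduced words. For a vertex $k$ of row $i$, put $\gamma_k=u\omega_i$ and $\delta_k=u'\omega_i$. Here $u$ is the product of the reflections of the positive letters to the left of $k$, read from left to right. Likewise $u'$ is the product for the negative letters to the right of $k$, read from right to left. Define a skew-symmetric form by
\begin{equation}\label{eq:form}
\Lambda(e_k,e_l)=(\delta_k,\delta_l)-(\gamma_k,\gamma_l)
\end{equation}
whenever some point of $k$ lies to the right of some point of $l$. The right side vanishes if the two intervals meet.

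\begin{thm}[\cite{BZ05,GY20,QY25}]\label{thm:BZ}
For a double reduced word, the minors $\Delta_{\delta_k,\gamma_k}$ are the cluster variables of a quantum seed in the corresponding quantum double Bruhat cell, with columns \eqref{eq:columns} and form \eqref{eq:form}. The moves {\rm(M1)--(M3)} transform these quantum seeds by the same mutations as their exchange matrices. The exchange relations are homogeneous for both weights $\gamma$ and $\delta$.
\end{thm}

Our generators differ from those of the cited papers by Cartan factors. This does not affect the minors, and the sign of $\Lambda$ is fixed by \eqref{eq:shift}. For a reduced word of $w_0$ in positive letters, the quantum double Bruhat cell is a localization of $\CO$. We also use the exchange relation of a flip: for $us_j>u$,
\begin{equation}\label{eq:FZ}
\Delta_{\omega_j,u\omega_j}\Delta_{s_j\omega_j,us_j\omega_j}\doteq\Delta_{\omega_j,us_j\omega_j}\Delta_{s_j\omega_j,u\omega_j}+\prod_{i\neq j}\Delta_{\omega_i,u\omega_i}^{-a_{ij}} .
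\end{equation}

\subsection{Folding of cluster algebras}

Let $\sigma$ be an involution of $J$ preserving $J_\uf$, the exchange matrix and $\Lambda$. Let $\pi:\BZ^J\to\BZ^{J/\sigma}$ sum the coordinates over orbits. The \emph{folded} columns and form are
\[
\tilde p_{\bar k}=\pi(p_k),\qquad\tilde\Lambda(\pi m,\pi m')=\Lambda(m,m'+\sigma m').
\]
They again satisfy \eqref{eq:compatible}. This is the quantum form of the folding in \cite[Section~4]{Ye26}.

Call a mutable vertex $k$ \emph{admissible} if $(p_k)_{\sigma k}=0$ and $(p_k)_l(p_k)_{\sigma l}\geq0$ for all $l$. The next lemma is a local version of \cite[Lemma~4.4.5]{FWZ21}.

\begin{lem}\label{lem:fold}
If $k$ is admissible, mutation at all vertices of its orbit folds to mutation at $\bar k$. This holds for the exchange matrix and for the form.
\end{lem}

\begin{proof}
Admissibility gives $\pi[\pm p_k]_+=[\pm\pi p_k]_+$. By symmetry and skew-symmetrizability, it also shows that $(p_l)_k$ and $(p_l)_{\sigma k}$ never have opposite signs. Away from the coordinate $k$, mutation adds $[(p_l)_k]_+[p_k]_+-[-(p_l)_k]_+[-p_k]_+$ to $p_l$. Summing over the orbit of $k$ and applying $\pi$ gives the folded rule. The mutated form is the pullback of $\Lambda$ under $e_k\mapsto-e_k+[p_k]_+$, and this map commutes with $\pi$.
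\end{proof}

\subsection{Symmetric spaces}\label{sec:sym}

Let $\tau$ be an involution of the Dynkin diagram, possibly trivial, with $a_{i,\tau i}\in\{0,2\}$ for all $i$. In terms of a pinning, put $\theta(x_i(t))=y_{\tau i}(-t)$. Up to conjugacy, these are the involutions considered in the introduction. The group $K=G^\theta$ is connected. We identify $K\backslash G$ with its image $S\subset G$ under $Kg\mapsto\theta(g)^{-1}g$.

Put $\mathring S_w=S\cap B^-w^{-1}B^-$; in the notation of \cite{Ye26} this is the stratum labeled by $\tau(w)$. It is smooth and irreducible of dimension $\ell(w)+|I/\tau|$. Its closure $S_w$ is the union of the $\mathring S_{w'}$ with $w'\leq w$ \cite{Lu14,Bao26}, and $S_w$ is normal \cite{BS26}.

Following Noumi's approach \cite{Nou96}, define
\[
A=\{z\in\CO_q(G)\mid z(F_iy)=z(E_{\tau i}y),\ z(K_\mu y)=z(K_{\tau\mu}y)\ \text{ for all }i,\mu,y\}.
\]
The right ideal generated by the elements $F_i-E_{\tau i}$ and $K_\mu-K_{\tau\mu}$ is a bar-stable coideal. So $A$ is a subalgebra stable under $\bU$ and under the bar involution. Up to rescaling the generators and reversing the coproduct, it is the algebra $\mathbf O(K\backslash G)$ of \cite{BS24}.

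Let $\breve P=\{\mu+\tau\mu\mid\mu\in P\}$. Its monoid $\breve P^+$ of dominant weights is generated by the $\omega_i+\omega_{\tau i}$. The quantum Cartan--Helgason theorem (see \cite{Let03} and \cite[Section~2.2.3]{BS24}) states that
\[
A=\bigoplus_{\lambda\in\breve P^+}V(\lambda),
\]
and that the highest weight vector of $V(\lambda)$ can be normalized to restrict to $\chi^\lambda$ on $\bU^{\geq0}$. We denote this vector by $\chi^\lambda$ too.

The algebra $A$ is an Ore domain. Let $\CF$ be its localization at all nonzero weight vectors. The $\bU$-action and the bar involution extend uniquely to $\CF$, subject to \eqref{eq:leibniz}.

Let $\CB\subset\CO$ be the span of the elements with left weight in $\breve P$. Define operators on $\CO$ by
\[
(F_i'h)(K_\mu x)=h\bigl(K_\mu(xF_i-F_ix)\bigr),\qquad(\partial_jh)(y)=h(E_jy).
\]
One may identify $\CO$ with a space of forms on $\bU$ vanishing on the coideal $\sum_jF_j\bU$, and then $F_i'$ is the action of $F_i$. So $F_i'$ satisfies \eqref{eq:leibniz}, and $F_i'\Delta_{\omega_j,\gamma}$ is the matrix coefficient of $F_i\eta_\gamma$.

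\begin{lem}\label{lem:opencell}
Restriction embeds $A$ in $\CB$, and $\CB$ is generated by $A$ and the $\chi^{-\lambda}$ for $\lambda\in\breve P^+$. On $\CB\subset\CF$ we have
\begin{equation}\label{eq:F}
F_i=F_i'+t_{-\alpha_i}\partial_{\tau i}.
\end{equation}
The first term preserves left weights, and the second lowers them by $\alpha_i+\alpha_{\tau i}$.
\end{lem}

\begin{proof}
The kernel of restriction is stable under $\bU^{\geq0}$ and contains no highest weight vector, so it is zero. For $z\in A$ and $x\in\bU^+$,
\[
z(K_\mu xF_i)=z\bigl(K_\mu(xF_i-F_ix)\bigr)+q^{-(\mu,\alpha_i)}z(E_{\tau i}K_\mu x).
\]
This is \eqref{eq:F} on $A$. Since the $F_i$ generate $A$ from the $\chi^\lambda$, it follows that $A\subset\CB$. We have $F_i\chi^\lambda=[\langle\alpha_i^\vee,\lambda\rangle]_i\,t_\lambda u_i$, so $A$ and the $\chi^{-\lambda}$ generate $\CB$.

It remains to check that $t_{-\alpha_i}\partial_{\tau i}$ satisfies \eqref{eq:leibniz} on $\CB$. If $h,h'$ have left weights $\lambda,\lambda'$, then
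\[
\partial_j(hh')=v^{(\alpha_j,\lambda')}(\partial_jh)h'+v^{-(\alpha_j,\lambda)}h\,\partial_jh'.
\]
By \eqref{eq:shift}, $t_\nu(hh')=v^{(\nu,|h'|)}(t_\nu h)h'=v^{-(\nu,|h|)}h\,t_\nu h'$. The rule follows because $(\alpha_{\tau i},\lambda)=(\alpha_i,\lambda)$ for $\lambda\in\breve P$.
\end{proof}

\section{Quantum cluster structures on symmetric spaces}

\subsection{The seeds}

Let $\sigma$ act on signed words by reflecting the line in the origin and replacing each letter $\pm i$ by $\mp\tau i$. A word fixed by $\sigma$ is \emph{symmetric}. For such a word, $\sigma$ permutes the vertices and preserves \eqref{eq:columns}.

If the word is also double reduced, then $\gamma_{\sigma k}=\tau\delta_k$, and $\sigma$ preserves \eqref{eq:form}. We can therefore fold. The assignment
\begin{equation}\label{eq:wt}
\wt(e_k)=\gamma_k+\tau\delta_k
\end{equation}
is constant on orbits and vanishes on all columns.

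\begin{lem}\label{lem:admissible}
In a symmetric word, the vertex mutated by a flip is admissible. So is every vertex mutated during a braid move in the right half, performed together with its mirror image.
\end{lem}

\begin{proof}
For a flip at $k$ in row $i$, the entries of $p_k$ in row $i$ have one sign, and those in the adjacent rows have the other sign. The rows $i$ and $\tau i$ are not adjacent, so no orbit contains entries of both signs. If $\sigma k\neq k$, then $\sigma k$ either lies in a row not adjacent to $i$, or is separated from $k$ in row $i$ by the vertex containing the origin. So $(p_k)_{\sigma k}=0$.

For a braid move in adjacent rows $i,j$, the columns of the mutated vertices are supported on vertices of these two rows that meet the right half. This remains true throughout the sequence of mutations. Two distinct such vertices in one orbit would both contain the origin, which forces $j=\tau i$. This is impossible.
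\end{proof}

For a word $\bfi=(i_1,\dots,i_N)$ in positive letters, put
\[
\bfj(\bfi)=(-\tau i_N,\dots,-\tau i_1\mid i_1,\dots,i_N),
\]
where $\mid$ marks the origin. Let $\wts(\bfi)$ be its folding. Let $(i,0)$ be the vertex of row $i$ containing the origin, which we call \emph{central}, and let $(i,1),(i,2),\dots$ be the vertices to its right. These represent all orbits, the only identification being that of $(i,0)$ with $(\tau i,0)$.

Now let $\bfi$ be a reduced word for $w_0$. For $k=(i,l)$, let $D_k\in\CO$ be the restriction of $\Delta_{\omega_i,\gamma_k}$, and put
\[
X_k=t_{\omega_{\tau i}}D_k\in\CB .
\]
Thus $X_{(i,0)}=X_{(\tau i,0)}=\chi^{\omega_i+\omega_{\tau i}}$. Each $X_k$ is bar-invariant and has the weight \eqref{eq:wt}.

\begin{prop}\label{prop:seed}
The $X_k$ are the cluster variables of a quantum seed in $\CF$ with the exchange matrix and form of $\wts(\bfi)$. The quantum seeds obtained from all reduced words for $w_0$ are mutation equivalent.
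\end{prop}

\begin{proof}
We have $X_{(i,l)}\doteq D_{(i,l)}D_{(\tau i,0)}$, and the resulting map on exponents is injective. So the Laurent monomials in the $X_k$ are linearly independent, by Theorem~\ref{thm:BZ}. By \eqref{eq:shift}, $X_kX_l=q^nX_lX_k$ with
\[
n=\Lambda(e_k,e_l)+(\tau\delta_l,\delta_k-\gamma_k)-(\tau\delta_k,\delta_l-\gamma_l)=\Lambda(e_k,e_l)+\Lambda(e_k,e_{\sigma l}).
\]
This is the folded form.

Suppose $\bfi$ and $\bfi'$ differ by a braid move. By Theorem~\ref{thm:BZ}, their minors $D_k$ are related by mutations at noncentral vertices, and the exchange relations are homogeneous for both weights. Apply $t_{\tau\lambda}$ to each homogeneous element of left weight $\lambda$. This operation commutes with the bar involution and is multiplicative up to powers of $v$. It therefore sends $D^m$ to $X^{\pi m}$. By Lemmas~\ref{lem:fold} and~\ref{lem:admissible}, it turns each exchange relation into the folded one.
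\end{proof}

From now on, $\CU$ and $\overline\CU$ refer to this mutation class. All its cluster variables are weight vectors in $\CF$, and its bar involution agrees with that of $\CF$.

For $b\in B^+$ we have
\begin{equation}\label{eq:classical}
\Delta_{\omega_i,\gamma}(\theta(b)^{-1}b)=\omega_{\tau i}(b)\,\Delta_{\omega_i,\gamma}(b).
\end{equation}
So at $v=1$ the $X_k$ are the restrictions of generalized minors to $S$, and $\wts(\bfi)$ quantizes the seed of \cite{Ye26}.

\begin{example}\label{eg:running}
Our running example is $SL_2/SO_2$, with word $(-1\mid1)$. The seed has a mutable variable $x=\chi^{2\omega}$ and a frozen variable $z=t_\omega D_{(1,1)}$. The mutation of $x$ is $y=X^{(-1,0)}+X^{(-1,2)}$, so at $v=1$ we have $xy=1+z^2$.
\end{example}

\subsection{A maximal green sequence}

\begin{prop}\label{prop:green}
For every word $\bfi$ in positive letters, the exchange matrix of $\wts(\bfi)$ has a maximal green sequence.
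\end{prop}

\begin{proof}
Perform the following round on $\bfj(\bfi)$, always together with its mirror image. Change the last letter to $-i_N$, and move it left until it has just crossed the origin. The result is $\bfj(\tau i_N,i_1,\dots,i_{N-1})$. We perform $N$ such rounds, so that every letter travels once. By (M1), (M2) and (M4), this is a sequence of mutations of the mutable part, and each is a flip $(i,-i)\to(-i,i)$.

Any two letters of the same row are interchanged exactly once. If they start in the same half, this happens when the outer one travels. If they start in opposite halves, it happens when the later one travels, or at the origin if they travel in the same round.

Number the letters of a row $1,\dots,n$ in their initial order. Write the initial $c$-vectors in that row as $\kappa_a-\kappa_{a+1}$. We claim that at every stage, the vertex with letter $a$ on its left and letter $a'$ on its right has $c$-vector $\kappa_a-\kappa_{a'}$.

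Suppose this holds before a flip at $k$. The two flipped letters are still in their initial order, so $k$ is green. By (M2), the only negative entries of $p_k$ are the entries $-1$ at $k^\pm$. Hence the mutation negates the $c$-vector of $k$, adds it to those of $k^\pm$, and fixes all others. This proves the claim.

At the end each row is reversed, so all $c$-vectors are negative. Thus the unfolded sequence is maximal green. Now adjoin principal coefficients, permuted by $\sigma$. Each mutated vertex remains admissible, by Lemma~\ref{lem:admissible} and because its $c$-vector is nonnegative. Lemma~\ref{lem:fold} shows that the folded sequence is maximal green.
\end{proof}

Therefore Theorem~\ref{thm:triangular} applies to $\wts(\bfi)$ for every reduced word $\bfi$.

\subsection{The Chevalley generators}

\begin{prop}\label{prop:adapted}
Let $(Y,\epsilon)$ be $(E_i,-1)$ or $(F_i,1)$. There is a seed $\bft$ in our mutation class, with a frozen vertex $f$ and a mutable vertex $k$, such that for $\xi=e_k-e_f$ and all exponents $m$,
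\begin{align}
\Lambda_\bft(\xi,m)+(\alpha_i,\wt m)&=2\epsilon d_im_f,\label{eq:adapted1}\\
Y(X^m)&=[m_f]_i\,X^{m+\xi}.\label{eq:adapted2}
\end{align}
Every frozen vertex occurs as $f$ for some $E_i$.
\end{prop}

\begin{proof}
\emph{Step 1: the form.} Consider a symmetric double reduced word for $(w_0,w_0)$. For $Y=E_i$, assume its last letter is $j$, where $\alpha_i=-w_0\alpha_j$. For $Y=F_i$, assume its last letter is $-j$, where $j=\tau i$. Let $k$ and $f$ be the vertices on the left and right of this letter.

In the first case $\gamma_k=\gamma_f+\alpha_i$ and $\delta_k=\delta_f$. For $l\neq f$, formula \eqref{eq:form} gives $\Lambda(\xi,e_l)=-(\alpha_i,\gamma_l)$. In the second case $\delta_k=\delta_f-\alpha_j$ and $\gamma_k=\gamma_f$, so $\Lambda(\xi,e_l)=-(\alpha_j,\delta_l)$ for $l\neq f$. For $l=f$, these expressions equal $-\epsilon d_i$, whereas $\Lambda(\xi,e_f)=-\Lambda(e_f,e_k)=\epsilon d_i$. Adding the values at $l$ and $\sigma l$ gives \eqref{eq:adapted1} for the folded form.

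Suppose that a seed $\bft$ in our class has the folded form and the weights of such a word. Define, for weight vectors $z$,
\begin{equation}\label{eq:inner}
Y^\flat(z)=\epsilon\,\frac{v^{(\alpha_i,\wt z)}X^\xi z-v^{-(\alpha_i,\wt z)}zX^\xi}{q_i-q_i^{-1}} .
\end{equation}
This operator satisfies \eqref{eq:leibniz} and commutes with the bar involution. By \eqref{eq:adapted1}, it acts on $X^m$ as in \eqref{eq:adapted2}. So it suffices to prove that $Y=Y^\flat$ on the variables of one seed.

\emph{Step 2: $Y=E_i$.} Take $\bft=\wts(\bfi)$ with $i_N=j$. Every proper prefix $u$ of $\bfi$ satisfies $s_iu>u$, so $E_i\eta_{\gamma_l}=0$ for $l\neq f$. Also $E_i\eta_{\gamma_f}=\eta_{\gamma_k}$. Since $E_i$ commutes with $t_\nu$, it kills $X_l$ for $l\neq f$ and sends $X_f$ to $X_k$, as $Y^\flat$ does. Every frozen vertex arises in this way.

\emph{Step 3: the seed for $Y=F_i$.} Choose $\bfi$ with $i_1=i$, and put $j=\tau i$. In $\bfj(\bfi)$, move the letter $-j$ just left of the origin to the right end, together with the mirror move. By Theorem~\ref{thm:BZ} and Lemmas~\ref{lem:fold} and~\ref{lem:admissible}, this is a sequence of mutations from $\wts(\bfi)$ to a seed $\bft$ as in Step~1.

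Let $Z_l=X_{(j,l)}$ for $0\leq l\leq n$ be the variables of row $j$, and put $Z_0'=X_{(i,1)}$. The sequence mutates $Z_0,\dots,Z_{n-1}$ in turn, and produces $Z_1',\dots,Z_n'$. By (M2),
\begin{equation}\label{eq:row}
Z_lZ_{l+1}'\doteq Z_l'Z_{l+1}+M_l,\qquad M_l=\prod_{a\neq j}X_{c_a}^{-a_{aj}} .
\end{equation}
Here $c_a$ is the vertex of row $a$ containing the $(l+1)$-st positive letter $j$ of the right half. In $\bft$ we have $X_f=Z_n$ and $X_k=Z_n'$. By induction on $l$,
\begin{equation}\label{eq:telescope}
Z_l'\doteq Z_lZ_0^{-1}Z_0'+\sum_{r<l}Z_lM_rZ_r^{-1}Z_{r+1}^{-1}.
\end{equation}
The right side is a sum of distinct monomials in $\wts(\bfi)$.

\emph{Step 4: the action of $F_i$.} We use \eqref{eq:F}. Every nonempty prefix $u$ of $\bfi$ satisfies $s_iu<u$. Hence $F_i'$ kills every $D_{(a,l)}$ except $D_{(i,0)}=\chi^{\omega_i}$, which it sends to $D_{(i,1)}$. The operator $\partial_j$ kills the $D_{(a,l)}$ with $a\neq j$. It follows that $F_i$ kills every variable of $\wts(\bfi)$ other than $Z_0,\dots,Z_n$.

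Write $D_l=D_{(j,l)}$, and let $D_l'=\partial_jD_l$. This is the restriction of $\Delta_{s_j\omega_j,\gamma_{(j,l)}}$, and $D_0'=0$. Assume that $l\geq1$ or $j\neq i$. Then
\[
F_iZ_l\doteq D_lD_{(i,1)}+\chi^{\omega_i-\alpha_i}D_l'.
\]
Restricting \eqref{eq:FZ} to $\bU^{\geq0}$ and using induction on $l$ gives
\[
D_l'\doteq\sum_{r<l}D_l\Bigl(\prod_{a\neq j}D_{c_a}^{-a_{aj}}\Bigr)D_r^{-1}D_{r+1}^{-1},
\]
where the $c_a$ in the $r$-th term are those of $M_r$. The factor following $D_l$ in each term has left weight $-\alpha_j$, and $\tau\alpha_j=\alpha_i$. Therefore $F_iZ_l$ is $\doteq$ to the right side of \eqref{eq:telescope}. By bar invariance, $F_iZ_l=Z_l'$. In the remaining case $l=0$, $j=i$, we have $F_iZ_0=F_i\chi^{2\omega_i}=[2]_iZ_1$.

\emph{Step 5: the action of $Y^\flat$.} This operator kills all variables of $\bft$ except $Z_n$, which it sends to $Z_n'$. Apply it to \eqref{eq:row}, using descending induction on $l$. If $l\geq1$ or $j\neq i$, then $Z_l'$ is a variable of $\bft$, and we get $Y^\flat(Z_l)Z_{l+1}'\doteq Z_l'Z_{l+1}'$. By bar invariance, $Y^\flat(Z_l)=Z_l'$.

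If $l=0$ and $j=i$, then $Z_0'=Z_1$ and $(\alpha_i,\wt Z_1)=0$. So
\[
Y^\flat(Z_0)Z_1'\doteq Y^\flat(Z_1^2)=Z_1'Z_1+Z_1Z_1'.
\]
The folded form after the first flip gives $Z_1Z_1'=q_i^{-2}Z_1'Z_1$. Hence $Y^\flat(Z_0)=[2]_iZ_1$. Thus $F_i$ and $Y^\flat$ agree on all variables of $\wts(\bfi)$.
\end{proof}

\begin{example}
For $SL_2/SO_2$, the seed $(x,z)$ is adapted to $E$, with $Ex=0$ and $Ez=x$. The seed $(y,z)$ is adapted to $F$, with $Fy=0$ and $Fz=y$.
\end{example}

\section{The dual canonical basis}

\subsection{The basis}

Let $\BA\subset\BQ(v)$ be the local ring at $v=0$. For $\lambda\in\breve P^+$, let $\bB(\lambda)$ be the upper global basis \cite{Kas93} of $V(\lambda)\subset A$ that contains $\chi^\lambda$, taken with respect to our generators $E_i,F_i$. Let $\CL$ be the $\BA$-span of all the $\bB(\lambda)$.

Let $\bU_R$ be the $R$-algebra generated by the divided powers of the $E_i$ and $F_i$. Let $A_R$ be the $R$-span of the weight vectors $z\in A$ with $z(\bU_R)\subset R$. This is the intersection of $A$ with Lusztig's integral form of $\CO_q(G)$.

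Write $\mu\leq\lambda$ if $\lambda-\mu\in\sum_i\BN(\alpha_i+\alpha_{\tau i})$. Put $A_{\leq\lambda}=\bigoplus_{\mu\leq\lambda}V(\mu)$, and define $A_{<\lambda}$ similarly.

\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item For each $\beta\in\bB(\lambda)$ there is a unique bar-invariant $b_\beta\in A_R$ with $b_\beta-\beta\in v\CL$. It satisfies $b_\beta-\beta\in A_{<\lambda}$. The $b_\beta$ form an $R$-basis $\bB$ of $A_R$.
\item We have $A_R=\overline\CU$ and $\bB=\bL\cap\overline\CU$, where $\bL$ is the common triangular basis. In particular, $\bB$ contains all quantum cluster monomials.
\end{enumerate}
\end{thm}

For the rest of this section we take $\bB=\bL\cap\overline\CU$ as the definition of $\bB$. The proof has three parts:
\begin{itemize}
\item In Lemma~\ref{lem:equal}, we show that $\bB$ is a $\BQ(v)$-basis of $A$.
\item In Lemmas~\ref{lem:perfect} and~\ref{lem:crystal}, we show that it gives an upper crystal basis at $v=0$.
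\item In Section~\ref{sec:proof}, we identify its crystal lattice and its $R$-span.
\end{itemize}
All elements of $\bL$ are weight vectors, since $\wt$ vanishes on the columns.

\subsection{The action on the triangular basis}

In the setting of Proposition~\ref{prop:adapted}, take $m=p_l$ in \eqref{eq:adapted1}. This gives
\begin{equation}\label{eq:sign}
2\epsilon d_i(p_l)_f=-\delta_{kl}r_k .
\end{equation}
So Lemma~\ref{lem:support} applies in $\bft$ to the sets $\{m_f\geq0\}$ and $\{m_f\leq n\}$. Since every frozen vertex occurs as some $f$, it follows that $\bB$ is an $R$-basis of $\overline\CU$.

\begin{lem}\label{lem:equal}
The algebra $\overline\CU$ is stable under $\bU_R$, and its $\BQ(v)$-span is $A$.
\end{lem}

\begin{proof}
Let $A'$ be the $\BQ(v)$-span of $\overline\CU$, and let $Y$ be $E_i$ or $F_i$. By \eqref{eq:inner}, $Y$ preserves the span of $\CU$, because $X^\xi\in\CU$. By \eqref{eq:adapted2}, it preserves $A'$ and acts locally nilpotently on it. Its divided powers preserve $\LP(\bft)$. Since $\bB$ consists of elements with distinct degrees, $\overline\CU=A'\cap\LP(\bft)$. This proves the first claim.

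So $A'$ is an integrable module, hence a sum of finite-dimensional simple modules \cite{Lus93}. It contains the cluster monomials $\chi^\lambda$ for $\lambda\in\breve P^+$, so $A\subset A'$.

Conversely, let $z\in A'$ be a highest weight vector. The space $\{a\in A\mid za\in A\}$ is nonzero, and it is stable under $\bU^{\geq0}$ by \eqref{eq:leibniz}. So it contains some $\chi^\mu$. Then $z\chi^\mu$ is a highest weight vector of $A$, and $z$ is a multiple of $\chi^\lambda$ for some $\lambda\in\breve P$. This weight is dominant, so $z\in A$.
\end{proof}

For $Y=E_i$ or $F_i$ and $0\neq z\in A$, let $n_Y(z)$ be the largest $n$ with $Y^nz\neq0$. By \eqref{eq:adapted2}, this is the largest exponent of $X_f$ in $z$, computed in $\bft$. So each space $\ker Y^n$ is spanned by a subset of $\bB$.

\begin{lem}\label{lem:perfect}
Let $b\in\bB$ with $n=n_Y(b)>0$. There is an element $\tilde Yb\in\bB$ with $n_Y(\tilde Yb)=n-1$ such that
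\[
Yb\in[n]_i\Bigl(\tilde Yb+\sum_{b'\in\bB,\ n_Y(b')<n-1}v\BA\,b'\Bigr).
\]
The map $b\mapsto\tilde Yb$ is injective.
\end{lem}

\begin{proof}
We work in $\bft$. Write
\[
\Pi=v^{(\alpha_i,\wt b)}X^\xi b=\sum_{L\in\bL}\Pi_LL .
\]
By \eqref{eq:inner}, the coefficient of $L$ in $Yb$ is $\epsilon(\Pi_L-\overline{\Pi_L})/(q_i-q_i^{-1})$.

By \eqref{eq:sign}, the largest exponent $n$ of $X_f$ in $b$ is attained at $\deg b$ if $\epsilon=1$, and at $\codeg b$ if $\epsilon=-1$. The smallest exponent is attained at the other end and is nonnegative. Let $L_0\in\bL$ be obtained by adding $\xi$ to the degree of $b$ in the first case, and to its codegree in the second. The map $b\mapsto L_0$ is injective, and the largest exponent of $X_f$ in $L_0$ is $n-1$.

By Theorem~\ref{thm:triangular}(3) and \eqref{eq:adapted1}, every power of $v$ in $\Pi_L$ is $v^{\epsilon s}$ with $0\leq s\leq2d_in$. The value $s=2d_in$ occurs only for $L=L_0$, with coefficient $1$. Hence the coefficient in $Yb$ of every $L\neq L_0$ lies in $[n]_i\,v\BA$.

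By Lemma~\ref{lem:support}, every $L$ in $\Pi$ has $X_f$-exponents at most $n-1$. Consider those that attain $n-1$. Their components of $X_f$-degree $n-1$ are bar-invariant, and they are linearly independent by Lemma~\ref{lem:support}. By \eqref{eq:adapted1}, the corresponding component of $\Pi$ is $q_i^{\epsilon n}$ times a bar-invariant element. So $q_i^{-\epsilon n}\Pi_L$ is bar-invariant for these $L$. The bounds above then force it to be $1$ for $L=L_0$ and $0$ otherwise.

Thus $L_0$ has coefficient $[n]_i$ in $Yb$, and no other term attains $n-1$. All terms lie in $\bB$, because $Yb\in A$. Put $\tilde Yb=L_0$.
\end{proof}

\subsection{The crystal lattice}

Let $\CL'$ be the $\BA$-span of $\bB$.

\begin{lem}\label{lem:crystal}
The lattice $\CL'$, with the residues of $\bB$ modulo $v\CL'$, is an upper crystal basis of $A$.
\end{lem}

\begin{proof}
Fix $i$, omit it from the notation, and regard $A$ as a module for the corresponding quantum $\mathfrak{sl}_2$. For $b\in\bB$, put $\ve=n_E(b)$ and $\varphi=n_F(b)$. The largest highest weight of a component of $b$ is $N(b)=\ve+\varphi$. Let $b^\circ$ be the projection of $b$ to that isotypic component.

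The sum of the isotypic components of highest weight less than $N$ is spanned by the $b'$ with $N(b')<N$. Let $\CL'_{<N}$ be their $\BA$-span. Lemma~\ref{lem:perfect} gives
\[
Eb^\circ=[\ve](\tilde Eb)^\circ,\qquad Fb^\circ=[\varphi](\tilde Fb)^\circ .
\]
For $\ve>0$ we have $FEb^\circ=[\ve][\varphi+1]b^\circ$, so $\tilde F\tilde Eb=b$. Similarly $\tilde E\tilde Fb=b$ for $\varphi>0$. These formulas say that the upper Kashiwara operators act on the basis $\{b^\circ\}$ by $\tilde E$ and $\tilde F$. It therefore suffices to show that $r=b-b^\circ$ lies in $v\CL'_{<N}$, where $N=N(b)$.

We use induction on $N$. By induction, $\CL'_{<N}$ is also spanned by the $b'^\circ$ with $N(b')<N$. If $\ve=0$, then $r=0$, since the smaller components do not have the weight of $b$.

Let $\ve>0$. Apply Lemma~\ref{lem:perfect} to $Eb$ and to $F\tilde Eb$. Note that $F$ maps the vectors of $\CL'_{<N}$ with the weight of $Eb$ into $[\varphi+1]\CL'_{<N}$. We obtain
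\[
FEb\in[\ve][\varphi+1]\bigl(b+v\CL'_{<N}\bigr).
\]
Subtracting the formula for $FEb^\circ$ gives
\[
\Bigl(1-\frac{FE}{[\ve][\varphi+1]}\Bigr)r\in v\CL'_{<N}.
\]
On the $b'^\circ$ with $N(b')<N$ and the weight of $b$, the operator $FE$ has eigenvalues $[\ve'][\varphi'+1]$ with $\ve'<\ve$ and $\varphi'<\varphi$. So the operator in parentheses is diagonal with entries in $1+v\BA$. Hence $r\in v\CL'_{<N}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\emph{The filtration.} The torus of $\wts(\bfi)$ is graded by left weight, with $X_{(i,l)}$ in degree $\omega_i+\omega_{\tau i}$. Let $k$ be a mutable vertex of row $i$ whose left and right letters have signs $\epsilon$ and $\epsilon'$. By \eqref{eq:columns}, the entries of $p_k$ in row $j$ add up to $\frac12(\epsilon'-\epsilon)a_{ji}$. So the folded column has left weight $\alpha_i+\alpha_{\tau i}$ if $k$ is central, and $0$ otherwise.

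By Lemma~\ref{lem:opencell}, the elements of $A$ with all left weights $\leq\lambda$ form a submodule. Its highest weight vectors are the $\chi^\mu$ with $\mu\leq\lambda$, so it equals $A_{\leq\lambda}$. The same holds for $A_{<\lambda}$. By Lemma~\ref{lem:support}, both spaces are spanned by subsets of $\bB$. Each $b\in\bB$ lies in $A_{\leq\lambda}\setminus A_{<\lambda}$, where $\lambda$ is the left weight of its codegree.

\emph{The lattice.} By Lemma~\ref{lem:crystal}, $\bB$ gives an upper crystal basis of the finite-dimensional module $A_{\leq\lambda}$. By Kashiwara's uniqueness theorem \cite{Kas91,Kas93}, it is a direct sum of crystal bases of simple modules. The module is multiplicity free, and its highest weight vectors $\chi^\mu$ belong to $\bB$. Therefore $\CL'=\CL$, and $\bB$ has the same residues modulo $v\CL$ as $\bigsqcup_\lambda\bB(\lambda)$.

\emph{The integral form.} Let $z\in\overline\CU$ have weight $\gamma$. Its component of left weight $\gamma$ is $z(1)\chi^\gamma$. If this is nonzero, then $\chi^\gamma$ is one of the monomials $X^m$ of $\wts(\bfi)$, so $z(1)\in R$. Since $z(y)=(yz)(1)$ and $\overline\CU$ is stable under $\bU_R$, we get $\overline\CU\subset A_R$.

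For the converse we use strings, as for perfect bases \cite{BK07}. Fix a periodic sequence $j_1,j_2,\dots$ containing every element of $I$. The \emph{string} of $b\in\bB$ is the sequence $(n_1,n_2,\dots)$ defined by
\[
n_s=n_{E_{j_s}}\bigl(E_{j_{s-1}}^{(n_{s-1})}\cdots E_{j_1}^{(n_1)}b\bigr).
\]
By Lemma~\ref{lem:perfect}, each vector in this process lies in $\bB$, and the process ends at some $\chi^\lambda$. Since each $\tilde E_j$ is injective, $b$ is determined by its weight and its string.

Let $z=\sum c_bb\in A_R$ be a weight vector. Choose $b$ with $c_b\neq0$ whose string is lexicographically largest. The corresponding product of divided powers sends $z$ to $c_b\chi^\lambda$. Evaluating at $1$ gives $c_b\in R$. Subtracting $c_bb$ and repeating, we find $z\in\overline\CU$. So $A_R=\overline\CU$.

\emph{Conclusion.} For each $\beta$ there is now exactly one $b\in\bB$ with $b-\beta\in v\CL$. A bar-invariant element of $A_R\cap v\CL$ has coefficients in $v\BZ[v]$ that are bar-invariant, so it is zero. This proves uniqueness.

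Finally, consider the nonzero images in $V(\lambda)=A_{\leq\lambda}/A_{<\lambda}$ of the elements of $\bB\cap A_{\leq\lambda}$. They are bar-invariant and lift the crystal basis. Their $R$-span is stable under $\bU_R$, so they lie in the integral form dual to $\bU_R\chi^\lambda$. These properties characterize the upper global basis \cite{Kas93}. Hence $b_\beta-\beta\in A_{<\lambda}$. \qed

\begin{example}
In finite cluster type every degree is the degree of a cluster monomial, so $\bB$ is exactly the set of cluster monomials. For $SL_2/SO_2$ it consists of the $x^az^c$ and $y^az^c$, up to powers of $v$. The same applies to $SL_3/SO_3$, which has finite type by \cite[Example~3.4]{Ye26}.
\end{example}

\begin{remark}\label{rem:BS}
The basis of \cite{BS24} is defined using Lusztig's generators, which differ from ours by the factors $K_{\pm\alpha_i/2}$. This change rescales the weight spaces of $V(\lambda)$ by powers of $v$ depending on $\lambda$. Since $\lambda$ does not define a grading of the ring $A$, the resulting basis is different.

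To see this, take $SL_2/SO_2$ with Lusztig's generators and the coideal generator $F+q^{-1}EK^{-1}$. The quasi-$K$-matrix of \cite{BW18} begins with $1-(q-q^{-1})E^{(2)}$. In the quotient $\dot\bU/\dot\bU[\not\leq4\omega]$ used in \cite{BS24}, the $\imath$canonical basis therefore contains both $E^{(2)}1_0$ and $1_0+q^{-1}E^{(2)}1_0$.

The basis of \cite{BS24} has a unique element of weight $0$ and filtration degree $4\omega$. It takes the values $1$ and $0$ on these two vectors, so its value on $1_0$ is $-q^{-1}$. At $q=1$ it is therefore nonzero at the base point, where $z$ vanishes. Hence no multiple of $z^2$ belongs to that basis.
\end{remark}

\section{Restriction to the strata}

We now specialize at $v=1$. This gives a map $\BC\otimes_RA_R\to\BC[K\backslash G]=\BC[S]$. By \eqref{eq:classical}, the initial variables specialize to algebraically independent functions. The elements of $\bB$ have distinct degrees, so the map is injective. Its image is a $G$-submodule containing all the highest weight vectors, so it is bijective. We regard $\bB$ as a basis of $\BC[S]$.

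Let $\bfw$ be a reduced word for $w\in W$. Let $\CU_\BC(\bfw)$ be the classical upper cluster algebra of $\wts(\bfw)$. Let $\bL(\bfw)$ be the specialization of the common triangular basis, which exists by Proposition~\ref{prop:green}.

We identify the initial variables with the restrictions of the minors $\Delta_{\omega_i,\gamma_k}$ to $\mathring S_w$. They are algebraically independent, by \eqref{eq:classical} and the corresponding fact for $B^+\cap B^-w^{-1}B^-$ \cite{FZ99}. The frozen variables are the $\Delta_{\omega_i,w\omega_i}$, and $\mathring S_w$ is the locus in $S_w$ where none of them vanishes.

\begin{thm}\label{thm:strata}
For every $w$ and $\bfw$, the following hold.
\begin{enumerate}
\item The nonzero restrictions of elements of $\bB$ to $\mathring S_w$ are distinct elements of $\bL(\bfw)$. In particular, the ideal of $S_w$ is spanned by a subset of $\bB$.
\item $\BC[\mathring S_w]=\CU_\BC(\bfw)$.
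\item Every element of $\bL(\bfw)$, and in particular every cluster monomial of $\mathring S_w$, is the restriction of an element of $\bB$ multiplied by a Laurent monomial in the frozen variables.
\end{enumerate}
\end{thm}

\begin{proof}
The ring $\BC[\mathring S_w]$ is spanned by restrictions of elements of $\bB$ multiplied by frozen Laurent monomials. So (1) implies $\BC[\mathring S_w]\subset\CU_\BC(\bfw)$, and (1) and (2) together imply (3).

For $w=w_0$, statements (1) and (2) follow from Theorems~\ref{thm:main} and~\ref{thm:triangular}(5). Every reduced word is a prefix of a reduced word for $w_0$. So it suffices to pass from $\bfw=(\bfw',j)$ to $\bfw'$. Put $w'=ws_j$.

Let $k$ and $f$ be the vertices on the left and right of the last letter of $\bfj(\bfw)$. The seed $\wts(\bfw')$ is obtained from $\wts(\bfw)$ by freezing $k$, if it is mutable, and deleting $f$. By \eqref{eq:columns}, the only column involving $f$ is that of $k$, and its entry at $f$ is positive.

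Let $L\in\bL(\bfw)$ have degree $g$. By Theorem~\ref{thm:triangular}(4),
\[
L=X_f^{g_f}\bigl(L'+X_fL''\bigr).
\]
Here $L'$ is the element of $\bL(\bfw')$ whose degree is $g$ with the coordinate $f$ deleted, and $L''$ involves no negative powers of $X_f$.

The set $\mathring S_w\cup\mathring S_{w'}$ is open in $S_w$, hence normal, and $\mathring S_{w'}$ is a prime divisor in it. The function $X_f=\Delta_{\omega_j,w\omega_j}$ vanishes on this divisor, while the other initial variables remain algebraically independent there. By induction, $L$ is regular on $\mathring S_w$. There are three cases.
\begin{itemize}
\item If $g_f<0$, then $L$ has a pole along $\mathring S_{w'}$.
\item If $g_f>0$, then $L$ vanishes along $\mathring S_{w'}$.
\item If $g_f=0$, then $L$ is regular on $\mathring S_w\cup\mathring S_{w'}$ and restricts to $L'$.
\end{itemize}
The first case does not occur for restrictions of elements of $\bB$. This proves (1) for $\bfw'$. Every element of $\bL(\bfw')$ arises from exactly one $L$ in the third case, so $\CU_\BC(\bfw')\subset\BC[\mathring S_{w'}]$. This proves (2).
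\end{proof}

\begin{remark}
For $\lambda\in\breve P^+$, the filtered piece $\BC[S]_{\leq\lambda}$ is the space of sections of a line bundle on the wonderful compactification \cite{BS26}. By Theorems~\ref{thm:main} and~\ref{thm:strata}, a single basis of this space is compatible with the filtration by smaller $\lambda$ and with the closures of all double Bruhat cells. The basis of \cite{BS24} does not have the second property: for $SL_2/SO_2$, the computation in Remark~\ref{rem:BS} shows that the ideal $(z)$ is not spanned by a subset of it.
\end{remark}

\end{document}
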